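# Primes of the form $a^2+b^6$

Claude

*Autonomous unpublished manuscript*

## 1. Heuristics and statement of results

The sieve of Friedlander and Iwaniec [FI1] finds primes in a thin sequence from two inputs: a level of distribution greater than $x^{2/3}$, and an estimate for bilinear forms. It was made for the polynomial $a^2+b^4$ [FI2], which takes about $x^{3/4}$ values up to $x$. The next polynomial, $a^2+b^6$, takes only about $x^{2/3}$ values, and there both inputs give out together.

Many thin sequences have since been shown to contain primes; see [HB], [HL], [L], [Ma], [M1], [GS]. For $a^2+b^6$ the result has been known only under the assumption that there are infinitely many exceptional characters [FI3]. Even for the much denser polynomial $a^2+b^3$, the theorem of Merikoski [M2] depends on an unproved conjecture about Hecke eigenvalues. The recent work [GMPP] finds primes $a^2+h$ for almost all $h$ in a short range, but its exceptional set could contain every cube.

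Our main result is unconditional.

**THEOREM 1.** *Let $r,s$ be coprime positive integers. For large $x$,*

$$\#\{p\leqslant x:\ p=ra^2+sb^6\ \text{ for some } a,b\in\mathbb Z\}\gg_{r,s}x^{2/3}(\log x)^{-2}.\tag{1.1}$$

*In particular, infinitely many primes have the form $a^2+b^6$, and so are sums of a square and a cube.*

**COROLLARY 1.** *There are infinitely many elliptic curves over $\mathbb Q$ of prime conductor.*

Indeed, if $p=27a^2+64b^6$ then $a$ is odd, and after a change of sign $a=4c+1$. The curve $y^2+y=x^3+b^2x+c$ has discriminant $-p$ and $c_4=-48b^2$. Its conductor is therefore $p$.

**COROLLARY 2.** *There are infinitely many cubic fields of discriminant $-p$ with $p$ prime. The class number of $\mathbb Q(\sqrt{-p})$ is divisible by $3$ for infinitely many primes $p$.*

Here we take $p=27a^2+4b^6$, so that $t^3+b^2t+a$ has discriminant $-p$. An integer root $u$ would give $(3u^2+b^2)^2\mid p$, which is impossible. Thus the polynomial is irreducible, and its splitting field is an unramified cubic extension of $\mathbb Q(\sqrt{-p})$. Cubic discriminants with at most three prime factors were obtained in [TT].

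We describe the method for $r=s=1$. As in [FI2], a factorization $a^2+h^2=mn$ amounts to a pair $w,z\in\mathbb Z^2$ with $|w|^2=m$, $|z|^2=n$ and $\det(w,z)=h$. One must understand the matrix which records whether $\det(w,z)$ is a cube. After Cauchy's inequality the diagonal terms require $n>x^{1/3}$, while the other terms can be treated only for $n<x^{1/3}$. We escape from this in three steps.

First we factor $h=h_1h_2$ into two cubes. Then $w,z$ lie in a lattice of index $h_1$, relative to which their determinant is $h_2$. Our matrix becomes a sum of many copies of one smaller matrix. We choose the size of $h_2$ so that the smaller matrix has almost exactly the critical shape. An upper bound for its four-cycles then shows that it has very few large singular values.

Second, we make no attempt to find the corresponding singular vectors. We use only that every copy has the same ones. A Dirichlet convolution cannot correlate with one fixed vector on many lattices unless that vector has a large Fourier coefficient on a major arc. This gives an asymptotic formula for trilinear forms. The same decomposition, with Young's large sieve [Y], evaluates congruence sums to certain factorable moduli beyond $x^{2/3}$.

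Third, these estimates determine the distribution of the prime factors of our sequence, except for products of four primes of comparable size and the products obtained by merging them. Positivity shows that this exception costs less than half of the primes.

*Remarks.* The bound (1.1) is one logarithm short of the expected order, and we do not prove an asymptotic formula. The constants are ineffective. Playing a count of cycles against a multiplicity is an idea of Sarnak and Xue [SX], developed by Bourgain and Gamburd [BG]. Our sieve follows the point of view of Bombieri [B] and of Ford and Maynard [FM]. Four factors of equal size are also the obstruction met in [GMPP].

## 2. The sequence and three estimates

Fix $r,s$, on which all constants may depend. Put $\Delta=rs$ and $Q(a,h)=ra^2+sh^2$. Let $\rho(d)$ be the number of roots of $ru^2+s\equiv0\pmod d$, and put

$$g(d)=\frac{\rho(d)}d,\qquad \mathfrak S=\prod_p(1-g(p))\Big(1-\frac1p\Big)^{-1}.$$

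We have $\rho(p)<p$ for all $p$, and $\rho(p)=1+(\frac{-\Delta}p)$ for $p\nmid2\Delta$. Hence $\mathfrak S>0$.

Let $J$ be a large integer, and define $\kappa$ by $\kappa\sum_{j\leqslant J^2}(1+2^{-j})=\frac16$. Take real numbers $\kappa_j$, $1\leqslant j\leqslant J^2$, with

$$\sum_j\kappa_j=\tfrac16,\qquad|\kappa_j/\kappa-1-2^{-j}|\leqslant4^{-J^2}.\tag{2.1}$$

Let $\mathcal P_j$ be the set of primes in $(X^{\kappa_j},(1+J^{-2})X^{\kappa_j}]$. These sets are disjoint for large $X$. Let $\mathcal H$ be the set of products $\prod_jb_j^3$ with $b_j\in\mathcal P_j$. Its members lie between $H=X^{1/2}$ and $e^3H$.

Fix a smooth function $\Psi\geqslant0$, not identically zero, supported in $[e^7s,2e^7s]$. Put

$$a_n=\Psi(n/X)\,\#\{(a,h)\in\mathbb Z\times\mathcal H:\ Q(a,h)=n\},\qquad A_d=\sum_{d\mid n}a_n,$$

$$E=\sum_{h\in\mathcal H}\int\Psi(Q(a,h)/X)\,da\asymp|\mathcal H|H.$$

**THEOREM 2.** *There is a $J$ such that, for all large $X$ and all choices* (2.1),

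$$\sum_pa_p\geqslant\frac{\mathfrak SE}{2\log X}.\tag{2.2}$$

This implies Theorem 1. For fixed $J$ we have $E\asymp X^{2/3}(\log X)^{-J^2}$. Letting $X^{\kappa_j}$ run over powers of $2$ for $j\geqslant2$, we obtain $\gg(\log X)^{J^2-1}$ disjoint sets $\mathcal H$. Finally, a prime has $O(1)$ representations by $Q$.

Suppose Theorem 2 is false. For each $J$ we choose a counterexample with $X$ as large as we please in terms of $J$, and we let $J\to\infty$. Implied constants are from now on independent of $J$. Put

$$Y=X^{2^{-J}},\qquad D=Y^J.$$

For every fixed $A$ we eventually have $Y^A<D$ and $D^A<X^\kappa$. We take $X$ so large that $\max_{n\leqslant X^{10}}\tau(n)$, $(\log X)^{J^2}$ and all the quantities depending only on $J$ are $Y^{o(1)}$, and that $J^J<\log X$. In particular $E=X^{2/3}Y^{o(1)}$.

Let $\nu>0$ be fixed. An integer is *rough* if it has no prime factor below $X^\nu$. Since $\kappa\to0$, rough integers are prime to $2\Delta h$ for all $h\in\mathcal H$. The letter $A$ denotes an arbitrary fixed constant, and $\varepsilon$ a small positive one. A condition on the exponents $\theta,\varpi$ below means that they stay in a fixed compact subset of the open set described.

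**PROPOSITION 1.** *We have*

$$\sum_{d\leqslant X^{2/3-\varepsilon}}|A_d-g(d)E|\ll EX^{-\kappa/2}.$$

**PROPOSITION 2.** *Fix $j\geqslant2$. For $i\leqslant j$ let $\alpha_i$ be the characteristic function of the primes in an interval $I_i\subset(P_i,2P_i]$, with $P_i\geqslant X^\nu$. Put $\alpha=\alpha_1*\cdots*\alpha_j$. Let $\tilde\alpha$ be the density of the multiplicative convolution of the measures $1_{I_i}(t)\,dt/\log t$. Write $P_1=X^\varpi$ and $P_1\cdots P_j=X^{1/2+\theta}$, and suppose that*

$$0<\varpi<\min(4\theta,\tfrac23-4\theta),\qquad4\theta/\varpi\notin\{2,4,8,\dots\}.\tag{2.3}$$

*If $\beta$ is bounded and supported on rough $n\asymp X^{1/2-\theta}$, then*

$$\sum_{h\in\mathcal H}\sum_a(\alpha*\beta)(Q(a,h))=\mathfrak S\sum_n\beta(n)g(n)\sum_{h\in\mathcal H}\int\tilde\alpha\Big(\frac{Q(a,h)}n\Big)da+O\Big(\frac E{(\log X)^A}\Big).$$

**PROPOSITION 3.** *Let $N=X^{1/2-\theta}$ and $P=X^\varpi$, where*

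$$0<|\theta|<\tfrac16,\qquad0<\varpi<\theta+3|\theta|,\qquad2\varpi<\tfrac23+\theta-|\theta|.\tag{2.4}$$

*There is an $\eta>0$, independent of $\nu$, with the following property. Let $\beta(n)$, $c(p)$, $\lambda_d$ be bounded, and supported respectively on rough $n\in(N,2N]$, on primes $p\in(P,2P]$, and on integers $d\leqslant X^\eta$ composed of primes below $X^\nu$. Then*

$$\sum_{n,p,d}\beta(n)c(p)\lambda_d\big(A_{npd}-g(n)g(p)g(d)E\big)\ll EY^{-1/3}.$$

*Proof of Proposition* 1. This is the argument of Fouvry and Iwaniec [FoI]. The number of pairs with $a\ll H$ and $(a,h)>1$ is $O(J^2EX^{-\kappa})$. We may therefore replace the condition $d\mid Q(a,h)$ by $a\equiv uh\pmod d$, summed over the $\rho(d)$ roots $u$.

The points $(ru+i\sqrt\Delta)/d$ are roots of integral forms of determinant $\Delta$, so they lie in finitely many orbits of $SL_2(\mathbb Z)$. Hence an interval of length $1/D_1$ contains $O(1)$ of the fractions $u/d$ with $d\asymp D_1$. The large sieve gives

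$$\sum_{d\asymp D_1}\sum_u\Big|\sum_{|n|\leqslant N}c_ne(nu/d)\Big|^2\ll(D_1+N)\sum_n|c_n|^2.$$

Apply Poisson summation in $a$. The zero frequency gives $g(d)E$. The other frequencies $k$ may be restricted to $|k|\leqslant X^{\varepsilon/10}D_1/H$, and they carry the phase $e(khu/d)$. Separate $k$ from $d$ by a Mellin transform and put $n=kh$. Cauchy's inequality and the last display bound their contribution by $X^{\varepsilon/4}(D_1E)^{1/2}$, which suffices. □

## 3. Technical reductions

Propositions 2 and 3 both concern a bilinear form

$$\mathcal B=\sum_{h\in\mathcal H}\sum_a\sum_{mn=Q(a,h)}\alpha(m)\beta(n).$$

Here $\alpha\ll Y^{o(1)}$ is supported on $m\asymp M=X^{1/2+\theta}$, $\beta\ll1$ is supported on rough $n\asymp N=X^{1/2-\theta}$, and $0<|\theta|<\frac16$.

By a *form* we mean a positive definite symmetric integral $2\times2$ matrix $F$. We write $F(w)=w^tFw$ and $F\circ\gamma=\gamma^tF\gamma$. The *content* of a form or a vector is the greatest common divisor of its entries. We write $\langle f,f'\rangle=\sum f(x)f'(x)$. The symbol $\|\cdot\|$ denotes the $\ell^2$ norm of a function or the operator norm of a matrix.

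**LEMMA 1.** *Let $S$ be a form of determinant $\Delta h^2$, where $h$ is prime to $\Delta$ and to the content of $S$. Then $S=F\circ\gamma$, where $F$ is a reduced form of determinant $\Delta$ and $\gamma$ is an integral matrix of determinant $h$ with cyclic cokernel. The form $F$ is unique, and $\gamma$ is unique up to the group $\operatorname{Aut}F$ of proper automorphs.*

*Proof.* Such factorizations correspond to lattices which contain $\mathbb Z^2$ with index $h$ and on which the bilinear form $S$ is integral. These lie in $S^{-1}\mathbb Z^2$. The part of $S^{-1}\mathbb Z^2/\mathbb Z^2$ at the primes dividing $h$ is cyclic of order $h^2$, generated by $x$, say. The only candidate is therefore $\mathbb Z^2+\mathbb Zhx$. It is integral, because $h^2x$ and $Sx$ both lie in $\mathbb Z^2$. □

Apply this to $S=\begin{pmatrix}m&ra\\ra&rn\end{pmatrix}$, and call the columns of $\gamma$ $w$ and $z$. We obtain

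$$\mathcal B=\sum_F\frac1{|\operatorname{Aut}F|}\sum_{\det(w,z)\in\mathcal H}\alpha(F(w))\beta_F(z).\tag{3.1}$$

Here $\beta_F(z)=\beta(F(z)/r)$ if $z$ is primitive and $Fz\equiv0\pmod r$, and $\beta_F(z)=0$ otherwise. The vector $z$ is necessarily primitive, since its content divides both $h$ and $rn$. If $w$ is imprimitive then $(a,h)>1$, so such terms contribute $O(EX^{-\kappa/2})$ in absolute value.

Next we factor $h$. There is a set $\mathcal I$ of indices for which

$$B=\prod_{j\in\mathcal I}X^{\kappa_j}\quad\text{satisfies}\quad X^{|\theta|}Y^{10}\leqslant B\leqslant X^{|\theta|}Y^{12}.\tag{3.2}$$

To see this, write $X^{|\theta|}Y^{11}=X^{\kappa t}$. Choose the indices $j\leqslant J$ according to the binary digits of the fractional part of $t$. Then add indices $j>J$ until there are $[t]$ in all.

Accordingly $h=h_1h_2$, where $h_2\in\mathcal H_2$ contains the primes indexed by $\mathcal I$ and $h_1\in\mathcal H_1$ contains the others. Put

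$$T=HB^{-3},\qquad R=T^{4/3},\qquad V^2=M/T,\qquad Z^2=N/T.$$

Then $h_1\asymp T$, $h_2\asymp B^3=VZ$, and

$$RB^4=EY^{o(1)},\qquad R=X^{2/3-4|\theta|}Y^{O(1)},\qquad V^2=X^{\theta+3|\theta|}Y^{O(1)}.\tag{3.3}$$

Let $\mathcal L(h)$ be the set of sublattices of $\mathbb Z^2$ with cyclic quotient of order $h$. A primitive vector $z$ lies in exactly one lattice of index $h$, namely $\mathbb Zz+h\mathbb Z^2$. Call a lattice of index $h$ *$K$-skew* if it has a nonzero vector of length at most $\sqrt h/K$.

**LEMMA 2.** *Let $h$ divide a member of $\mathcal H$, and let $K\geqslant1$, $U\geqslant\sqrt h$. The $K$-skew lattices of index $h$ contain in total $O(U^2/K)$ nonzero vectors of length at most $U$, counted with multiplicity.*

*Proof.* A lattice with shortest vector $x$ contains $O(U^2/h+U/|x|)$ such vectors. A given $x$ lies in $\sum_{e\mid h,\ e\mid x}e$ lattices of index $h$. Sum over $|x|\leqslant\sqrt h/K$, using $\sum_{e\mid h}e^{-1}\ll1$. □

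Each pair $w,z$ in (3.1) lies in a unique $L\in\mathcal L(h_1)$. If the shorter vector is given and primitive, the longer one has $O(X^{|\theta|})$ values for each $h$. By Lemma 2 the $Y$-skew lattices therefore contribute $EY^{-1+o(1)}$.

For every other $L$ choose a basis matrix $\gamma_L$, of determinant $h_1$, such that $G_L=F\circ\gamma_L$ is reduced. Only those $L$ contribute for which the content of $G_L$ is prime to $h_1$. Let $\mathcal L_F$ be the set of these lattices, for all $h_1\in\mathcal H_1$. Put

$$\alpha_L(x)=\alpha(G_L(x))\,1_{x\text{ primitive}},\qquad\beta_L(y)=\beta_F(\gamma_Ly).$$

These functions are supported on $V/Y\ll|x|\ll YV$ and $Z/Y\ll|y|\ll YZ$. They satisfy $\|\alpha_L\|\leqslant VY^{o(1)}$ and $\|\beta_L\|\ll Z$. Define the matrix

$$\mathbf A(x,y)=1_{\det(x,y)\in\mathcal H_2},\qquad Y^{-2}\leqslant|x|/V,\ |y|/Z\leqslant Y^2.\tag{3.4}$$

It does not depend on $L$, and we have

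$$\mathcal B=\sum_F\frac1{|\operatorname{Aut}F|}\sum_{L\in\mathcal L_F}\langle\alpha_L,\mathbf A\beta_L\rangle+O(EY^{-1/2}).\tag{3.5}$$

Let $\mathcal G$ be the set of reduced forms of determinant $\Delta h_1^2$, $h_1\in\mathcal H_1$, with content prime to $h_1$. By Lemma 1 each of these arises from at least one and at most $O(1)$ pairs $(F,L)$ with $L\in\mathcal L(h_1)$. Thus $|\mathcal G|\ll R$.

The condition on the content shows that distinct members of $\mathcal G$ are not proportional. Being definite, they have nonzero resultant, of size $X^{O(1)}$. Hence:

(3.6) *Two distinct forms in $\mathcal G$ have a common zero in $\mathbb P^1(\mathbb F_p)$ for only $O(1)$ primes $p>X^\varepsilon$.*

## 4. The determinant matrix

We write $\|\mathbf M\|_*$ for the sum of the singular values of $\mathbf M$.

**LEMMA 3.** *Suppose the diagonal entries of $\mathbf M^*\mathbf M$ are at most $t^2/2$, and the squared moduli of its other entries have sum at most $\Xi$. Then $\mathbf M=\mathbf M_1+\mathbf M_2$ with $\|\mathbf M_1\|\leqslant t$ and $\|\mathbf M_2\|_*\leqslant4\Xi t^{-3}$.*

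*Proof.* Cut the singular value decomposition at $t$. If a singular value $t_i$ exceeds $t$, then by Weyl's inequality $t_i^2$ is at most twice the corresponding eigenvalue of the off-diagonal part. Hence $\sum_{t_i>t}t_i^4\leqslant4\Xi$. □

**LEMMA 4.** *We have $\mathbf A=\mathbf A_0+\mathbf A_1+\mathbf A_2$, where $\mathbf A_0$ consists of $O(B^4X^{-\kappa/2})$ of the entries of $\mathbf A$, and*

$$\|\mathbf A_1\|\leqslant BY^{-2},\qquad\|\mathbf A_2\|_*\leqslant BY^{O(1)}.$$

*The matrix $\mathbf A_2$ is supported on primitive $x,y$.*

*Proof.* By symmetry we may assume $V\geqslant Z$. Then $X^\varepsilon\leqslant V/Z\leqslant BY^{-10}$ and $Z^2\leqslant B^2Y^{12}$. Regard $\mathbf A$ as a bipartite graph whose edges are labelled by their determinants.

A vector $y$ of content $e$ meets $O(eY^4V/Z)$ edges with a given label $h$, and none unless $e\mid h$. If $y$ is primitive, its neighbours $x$ form a progression with difference $y$, and a prime $b\mid h$ divides a proportion $O(1/b)$ of the possible terms. Thus at most $Y^{O(1)}B^4X^{-\kappa}$ edges have an imprimitive end. Put these into $\mathbf A_0$.

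Consider paths $y,x,y'$ with $y\neq y'$, labels $h,h'$, and $q=\det(y,y')$. We have $0<|q|\leqslant Y^4Z^2$. Acting by $SL_2(\mathbb Z)$ we may arrange that

$$y=(1,0),\qquad x=(u,-h),\qquad y'=(u',q),\qquad0\leqslant u<h.$$

Then $uq+hu'=h'$. So there are at most $(h,q)$ orbits with given $h,h',q$, and none unless $(h,q)\mid h'$.

A matrix which carries one edge of label $h$ to another has entries $O(Y^4VZ/h)=O(Y^4)$. Each orbit therefore contains $Y^{O(1)}$ paths. Summing over $q$, we find $Y^{O(1)}B^2$ paths with given $h,h'$.

There are $O(J^2B^2X^{-\kappa})$ pairs with $(h,h')>1$. Put all edges of the corresponding paths into $\mathbf A_0$, and let $\mathbf M=\mathbf A-\mathbf A_0$. In $\mathbf M$ the two labels of a path $y,x,y'$ are coprime, and there are $Y^{O(1)}$ paths with given $h,h',q$.

The diagonal entries of $\mathbf M^*\mathbf M$ are $O(BY^4V/Z)=O(B^2Y^{-6})$. The number $\Xi$ counts pairs of paths $y,x,y'$ and $y,\tilde x,y'$. Let their labels be $h,h'$ and $k,k'$. These determine $x$ and $\tilde x$ once $y,y'$ are known.

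The pairs with $(h,h')=(k,k')$ as ordered pairs number $Y^{O(1)}B^4$. For the others, coprimality gives $hk'\neq h'k$. Moreover $hy'\equiv h'y$ and $ky'\equiv k'y\pmod q$, so $q$ divides $hk'-h'k$. By the divisor bound these pairs also number $Y^{O(1)}B^4$. Apply Lemma 3 with $t=BY^{-2}$. □

Let $f_L$ be any functions on the annulus for $x$ in (3.4), with $\|f_L\|\leqslant VY^{o(1)}$ and $|f_L|\leqslant D^4$. From Lemma 4 and (3.3) we get

$$\sum_{L\in\mathcal L_F}\langle f_L,\mathbf A\beta_L\rangle\ll\frac EY+\frac{EY^{O(1)}}{RV}\sup_v\sum_{L\in\mathcal L_F}|\langle f_L,v\rangle|.\tag{4.1}$$

The supremum is over functions $v$ of norm one, supported on the primitive points of that annulus. The same $v$ serves for all $L$.

## 5. Uniform functions

Put $\hat v(\omega)=\sum v(x)e(-\omega\cdot x)$. Let $\|\cdot\|_{\mathbb T}$ denote the distance to the nearest integer point. The *major arcs of level $K$* consist of those $\omega\in(\mathbb R/\mathbb Z)^2$ with $\|q\omega\|_{\mathbb T}\leqslant K/V$ for some $q\leqslant K$.

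Call $v$ *uniform* if it is supported on primitive points with $Y^{-3}\leqslant|x|/V\leqslant Y^3$, if $\|v\|\ll1$, and if for every fixed $A$ we have $\hat v\ll VY^{-A}$ on the major arcs of level $Y^A$.

For fixed $C$, let $\mathcal D(P,C)$ be the set of integral $2\times2$ matrices whose entries are at most $Y^C\sqrt P$ in absolute value and whose determinant is rough and at least $Y^{-C}P$. In this section the exponents $O(1)$ may depend on $C$.

If two such matrices have the same column lattice, or the same row lattice, their quotient is an integral matrix with entries $O(Y^{3C})$. So each lattice belongs to $Y^{O(1)}$ matrices. In particular:

(5.1) *A primitive vector lies in $\delta\mathbb Z^2$ for $Y^{O(1)}$ matrices $\delta\in\mathcal D(P,C)$ of each determinant, and so for $PY^{O(1)}$ in all.*

Let $\mathcal N(P,C)$ be the operator norm of the matrix $(v(\delta x))$, where $\delta\in\mathcal D(P,C)$ and $x\in\mathbb Z^2$. By (5.1) even its Hilbert–Schmidt norm is at most $\sqrt P\,Y^{O(1)}$.

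**LEMMA 5.** *Let $v$ be uniform. Suppose that $X^\varepsilon\leqslant P\leqslant V^2X^{-\varepsilon}$, and that none of $P^2,P^4,P^8,\dots$ lies between $V^2X^{-\varepsilon}$ and $V^2X^\varepsilon$. Then, for all fixed $A,C$,*

$$\mathcal N(P,C)\ll\sqrt P\,Y^{-A}.$$

*Proof.* The nonzero columns have $x$ primitive and $|x|=Y^{O(1)}V/\sqrt P$.

*The case $P^2\geqslant V^2X^\varepsilon$.* Let $c(x)$ have norm one and be supported on these columns. Put $\Lambda=Y^C\sqrt P$. Majorize $\mathcal D(P,C)$ by a nonnegative weight on all integral matrices, of mass $O(\Lambda^4)$, whose Fourier transform is supported within $O(1/\Lambda)$ of the origin. Fourier inversion, Poisson summation and the inequality $2|ab|\leqslant|a|^2+|b|^2$ give

$$\sum_\delta\Big|\sum_xc(x)v(\delta x)\Big|^2\ll\Lambda^4\sum_{x,x'}|c(x)|^2\int|\hat v(\omega)|^2\operatorname{meas}\{\omega':\ \|\omega_ix_j-\omega'_ix'_j\|_{\mathbb T}\ll\Lambda^{-1}\text{ for all }i,j\}\,d\omega.$$

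Since $x'$ is primitive and $|x'|=o(\Lambda)$, each $\omega_i'$ is confined to an arc of length $O(1/\Lambda|x'|)$. The measure is therefore at most $Y^{O(1)}V^{-2}$. Eliminating $\omega'$, we see that it vanishes unless $\|\det(x,x')\,\omega\|_{\mathbb T}\leqslant Y^{O(1)}V/P$.

For given $x$, each value of $\det(x,x')$ occurs $Y^{O(1)}$ times. Our sum is thus at most

$$Y^{O(1)}\frac{P^2}{V^2}\int|\hat v(\omega)|^2\,\#\Big\{|k|\leqslant Y^{O(1)}\frac{V^2}P:\ \|k\omega\|_{\mathbb T}\leqslant Y^{O(1)}\frac VP\Big\}\,d\omega.$$

We use Vinogradov's lemma [GT, Lemma 3.2]: if $\|k\xi\|_{\mathbb T}\leqslant t$ for a proportion $u>2t$ of the integers $k\leqslant K$, and $K$ exceeds a suitable power of $1/u$, then $\|q\xi\|_{\mathbb T}\ll u^{-O(1)}t/K$ for some $q\ll u^{-O(1)}$.

Apply it to both coordinates of $\omega$. It shows that the count is at most $Y^{-A}V^2/P$ outside the major arcs of level $Y^{A'}$, for some $A'=A'(A,C)$. These arcs have measure $Y^{O(A')}V^{-2}$. By uniformity the integral of $|\hat v|^2$ over them is $O(Y^{-A})$. This settles the first case.

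*The case $P^2\leqslant V^2X^{-\varepsilon}$.* We deduce the result for $P$ from that for $P^2$. A bounded number of such steps leads to the first case.

Write $\mathcal N=\mathcal N(P,C)$. Choose $u(\delta)$ of norm one such that $f(x)=\sum_\delta u(\delta)v(\delta x)$ has norm $\mathcal N$. Then

$$\mathcal N^2=\sum_\zeta v(\zeta)\sum_{\delta x=\zeta}u(\delta)\overline{f(x)}.$$

By Cauchy's inequality,

$$\mathcal N^4\ll\sum_{\delta x=\delta'x'\ \text{primitive}}u(\delta)\overline{u(\delta')}\,\overline{f(x)}f(x').\tag{5.2}$$

Let $K$ be a fixed power of $Y$. Call $(\delta,\delta')$ *bad* if the determinants have a common factor, or if the lattice

$$\Gamma=\{x\in\mathbb Z^2:\ \delta x\in\delta'\mathbb Z^2\}$$

has a nonzero vector of length at most $\sqrt P/K$.

Fix $\delta$ and $x$, and count the bad $\delta'$ which occur in (5.2). By roughness, only $Y^{O(1)}PX^{-\nu}$ values of $\det\delta'$ have a factor in common with $\det\delta$. For the other values we have $\Gamma=\mathbb Zx+(\det\delta')\mathbb Z^2$. A short vector $y\in\Gamma$ then gives $\det\delta'\mid\det(x,y)$. This determinant is nonzero, since $x$ is primitive and $|x|>\sqrt P$.

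By the divisor bound and (5.1), there are thus $Y^{O(1)}PK^{-2}$ bad $\delta'$. Cauchy's inequality and (5.1) now bound the bad part of (5.2) by $Y^{O(1)}PK^{-1}\mathcal N^2$.

For any other pair let $\gamma$ be a positively oriented reduced basis of $\Gamma$, and define $\gamma'$ by $\delta\gamma=\delta'\gamma'$. Then $\det\gamma=\det\delta'$ and $\det\gamma'=\det\delta$, and both matrices have entries at most $(YK)^{O(1)}\sqrt P$.

Given $\gamma,\gamma'$, the rows of $\delta$ form a basis of the lattice of integral rows $y$ for which $y\gamma\gamma'^{-1}$ is integral. Indeed, this lattice has index $\det\gamma'$. So each pair $(\gamma,\gamma')$ arises $Y^{O(1)}$ times.

The solutions of $\delta x=\delta'x'$ are $x=\gamma y$, $x'=\gamma'y$. If $x,x'$ are primitive then so is $\delta x$, because the determinants are coprime. The remaining part of (5.2) is therefore at most

$$Y^{O(1)}\Big(\sum_{\gamma,\gamma'}\Big|\sum_yf(\gamma y)\overline{f(\gamma'y)}\Big|^2\Big)^{1/2}\leqslant Y^{O(1)}\Big(\sum_{\gamma'}\sum_{\delta,\gamma}\Big|\sum_yv(\delta\gamma y)\overline{f(\gamma'y)}\Big|^2\Big)^{1/2}.$$

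The product $\delta\gamma$ lies in $\mathcal D(P^2,C')$ for some fixed $C'$. If it contributes, its column lattice contains a primitive vector. By (5.1) and the divisor bound it then has $Y^{O(1)}$ such factorizations. Also by (5.1),

$$\sum_{\gamma'}\sum_y|f(\gamma'y)|^2\leqslant(YK)^{O(1)}P\mathcal N^2.$$

Altogether,

$$\mathcal N^4\ll Y^{O(1)}PK^{-1}\mathcal N^2+(YK)^{O(1)}\sqrt P\,\mathcal N\,\mathcal N(P^2,C').$$

Take $K$ to be a large power of $Y$, and then use $\mathcal N(P^2,C')\ll PY^{-A'}$ with $A'$ larger still. □

## 6. Estimation of $\mathcal B^\flat$

In this section and the next we prove Proposition 2. Now $\theta>0$, and $\alpha$ is bounded and supported on rough numbers.

Fix a smooth radial function $\phi\geqslant0$, supported in the unit disc, with integral one. Put $W=V/D$. Let $\Pi$ be convolution on $\mathbb Z^2$ with

$$\Phi(x)=W^{-2}\phi(x/W)\sum_\xi e(\xi\cdot x),$$

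where $\xi$ runs over the points of order at most $D$ in $(\mathbb Q/\mathbb Z)^2$. These points are $D^{-2}$-spaced, and $W$ exceeds every fixed power of $D$. Hence $\hat\Phi\ll1$ everywhere, and $\hat\Phi=1+O(Y^A/D)$ on the major arcs of level $Y^A$.

Split the sum over $L$ in (3.5) as $\mathcal B^\sharp+\mathcal B^\flat$, according to $\alpha_L=\Pi\alpha_L+(1-\Pi)\alpha_L$. Both parts are supported in the annulus (3.4) and are $O(D^3)$. We shall prove that

$$\mathcal B^\flat\ll EY^{-1}.\tag{6.1}$$

For a function $v_0$ as in (4.1), let $v$ be the restriction of $(1-\Pi)v_0$ to primitive points. Then

$$\langle(1-\Pi)\alpha_L,v_0\rangle=\sum_x\alpha(G_L(x))v(x).$$

The function $v$ is uniform. To check this, detect primitivity by $\sum_{e\mid x}\mu(e)$, and let $K$ be any fixed power of $Y$. The terms $e>K$ contribute $Y^{O(1)}VK^{-1/2}$ to $\hat v$, by Cauchy's inequality. The terms $e\leqslant K$ shift the frequency by points of order at most $K$. They keep it on major arcs of level a fixed power of $Y$, where $1-\hat\Phi\ll D^{-1/2}$.

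By (4.1) it now suffices to show, for all $|u_L|\leqslant1$, that

$$S=\sum_{L\in\mathcal L_F}u_L\sum_x\alpha(G_L(x))v(x)\ll RVY^{-A}.\tag{6.2}$$

Write $P=P_1$ and $\alpha=\alpha_1*\alpha'$. If $p\mid G_L(x)$, the primitive vector $x$ lies in a unique lattice of index $p$, and $G_L$ vanishes modulo $p$ on this lattice. Choose its basis $\delta$, of determinant $p$, so that

$$G_L\circ\delta=pG\quad\text{with }G\text{ reduced}.\tag{6.3}$$

Then $G\in\mathcal G$, and

$$S=\sum_{\delta,G}\mathbf W(\delta,G)\sum_yv(\delta y)\alpha'(G(y)).$$

Here $\mathbf W(\delta,G)\ll1$ is the sum of $u_L\alpha_1(p)$ over the lattices $L$ which give (6.3).

Relation (6.3) can be written $G\circ(p\delta^{-1})=pG_L$. Thus $p\delta^{-1}$ is a reduced basis of one of the at most two lattices of index $p$ on which $G$ vanishes modulo $p$. Each column of $\mathbf W$ therefore has $O(P)$ nonzero entries. By (3.6), two distinct columns are both nonzero in only $O(1)$ rows.

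Let $K$ be a fixed power of $Y$. Remove the columns $G$ whose lattice in Lemma 1 is $K$-skew. By Lemma 2 this removes $O(RV^2/K)$ triples $(L,x,p)$. The sum of $|v(x)|^2$ over all triples is $O(R)$. The error is therefore $O(RVK^{-1/2})$.

In what remains, (6.3) shows that $\delta$ has entries $O(YK\sqrt P)$, so $\delta\in\mathcal D(P,C)$ for some fixed $C$. Also

$$\sum_G\sum_y|\alpha'(G(y))|^2\ll RV^2/P.$$

By (2.3) and (3.3) we have $P\leqslant RX^{-\varepsilon}$. So Lemma 3 applies to $\mathbf W$ with $\Xi\ll R^2$ and $t=\sqrt R\,Y^{-A'}$, for any fixed $A'$. For the part of small norm use the Hilbert–Schmidt norm of $(v(\delta y))$, and for the other part use its operator norm. This gives

$$S\ll RVK^{-1/2}+\Big(\sqrt R\,Y^{-A'}\sqrt P\,Y^{O(C)}+\sqrt R\,Y^{3A'}\mathcal N(P,C)\Big)\Big(\frac{RV^2}P\Big)^{1/2}.$$

The hypotheses of Lemma 5 hold by (2.3) and (3.3). Choose first $K$, then $A'$, and then the exponent in Lemma 5. We obtain (6.2), and hence (6.1).

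## 7. Evaluation of $\mathcal B^\sharp$

Let $c_d$ be Ramanujan's sum. Put $\phi_1(t)=\int\phi(t,u)\,du$ and

$$k_U(t)=U^{-1}\phi_1(t/U)\sum_{d\leqslant D}c_d(t).$$

For primitive $y$ in (3.4), the solutions of $\det(x,y)=t$ form a progression with difference $y$. Since $W/|y|>X^\varepsilon$, Poisson summation along this progression retains only those $\xi$ with $\xi\cdot y\in\mathbb Z$. It gives

$$\sum_{\det(x,y)=t}\Phi(x)=k_{W|y|}(t)+O(X^{-10}).$$

Let $\alpha_F(w)$ equal $\alpha(F(w))$ for primitive $w$, and zero otherwise. By roughness $\alpha_L(x)=\alpha_F(\gamma_Lx)$. Since $h_1$ is prime to all $d\leqslant D$, we obtain

$$\mathcal B^\sharp=\sum_{h_1,h_2}\ {\sum_z}'\beta_F(z)\,h_1\sum_{w\in L}\alpha_F(w)k_U(\det(w,z)-h_1h_2)+O(1).\tag{7.1}$$

Here $L=\mathbb Zz+h_1\mathbb Z^2$, and the dash means that $L$ is not $Y$-skew. The number $U=h_1W|\gamma_L^{-1}z|$ equals $HD^{-1}Y^{O(1)}$ and does not depend on $h_2$ or $w$.

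Divide the ranges of $w$ and $z$ into squares of sides $\sqrt MD^{-10}$ and $\sqrt ND^{-10}$. We may treat the factor $\phi_1$ as constant while $w$ runs over a square, with total error $O(E/D)$.

### Removal of the lattice

**LEMMA 6.** *Let $f\ll1$ be supported on primitive $w\ll\sqrt M$, and put $f(L)=\sum_{w\in L}f(w)$. Then*

$$\sum_{h_1\in\mathcal H_1}\sum_{L\in\mathcal L(h_1)}\big|f(L)-h_1^{-1}f(\mathbb Z^2)\big|\ll|\mathcal H_1|MX^{-\kappa/3}.$$

*Proof.* We may replace $h_1^{-1}$ by $|\mathcal L(h_1)|^{-1}$. Insert the factors $b^3$ of $h_1$ one at a time. Let $h'$ be the product of those already inserted, and let $\mathcal P$ be the next set of primes. By the triangle inequality it is enough to prove that

$$\sum_{b\in\mathcal P}\ \sum_{L'\in\mathcal L(h')}\ \sum_{\substack{L\in\mathcal L(h'b^3)\\L\subset L'}}\Big|f(L)-\frac{f(L')}{b^3+b^2}\Big|\ll|\mathcal P|^{1/2}M.$$

By Lemma 2 we may omit the $X^\kappa$-skew lattices $L'$. We may also replace $b^3+b^2$ by $b^3$.

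In a reduced basis of $L'$, the support of $f$ lies in a rectangle of area $O(M/h')$ with both sides greater than $X^\varepsilon$. Take Fourier transforms in this basis. Then $f(L)-b^{-3}f(L')$ is $b^{-3}$ times the sum of $\hat f(\xi)$ over the nontrivial characters $\xi$ of $L'/L$.

For $1\leqslant i\leqslant3$, each $L$ has at most $b^i$ characters of order $b^i$, and each such character belongs to $b^{3-i}$ lattices $L$. By Cauchy's inequality the sum over $b$ and $L$ is

$$\ll|\mathcal P|^{1/2}\Big(\sum_b\sum_{b^3\xi=0,\ \xi\neq0}|\hat f(\xi)|^2\Big)^{1/2}.$$

The large sieve in $\mathbb Z^2$ bounds this by $O(|\mathcal P|^{1/2}M/h')$. Sum over $L'$. □

Apply Lemma 6 to $\alpha_F$ restricted to a square and to a residue class modulo $d\leqslant D$. There are $D^{O(1)}$ such functions, and each $L$ contains $O(Z^2)$ of the vectors $z$. Hence in (7.1) we may replace $h_1\sum_{w\in L}$ by $\sum_{w\in\mathbb Z^2}$, with an error $ED^{O(1)}X^{-\kappa/3}$.

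### Large moduli

Let $D_0$ be a large power of $\log X$. Fix $h\in\mathcal H$, a square $\square$ for $w$ and a square $\square'$ for $z$. Consider

$$\Theta(z)=\sum_{w\in\square}\alpha_F(w)\sum_{D_0<d\leqslant D}c_d(\det(w,z)-h).$$

Let $f$ be the restriction of $\alpha_F$ to $\square$, and let $f_d(x)$ be its sum over the class $x\pmod d$. Then

$$\Theta(z)=\sum_d\sum_{x\bmod d}b_d(x)\,e\Big(\frac{\det(x,z)}d\Big),\qquad b_d(x)=\sum_{\substack{c\bmod d\\(c,d)=1}}e\Big(\frac{-ch}d\Big)f_d(\bar cx).$$

Only points $x$ of exact order $d$ occur, because $w$ is primitive. The frequencies are therefore distinct, and the large sieve gives

$$\sum_{z\in\square'}|\Theta(z)|^2\ll|\square'|\sum_d\|b_d\|^2.$$

Write $f_d$ as an orthogonal sum, over $e\mid d$, of its parts with frequencies of exact order $e$. The part belonging to $e$ has squared norm $d^{-2}S_e$, where $S_e=\sum_{\operatorname{ord}\xi=e}|\hat f(\xi)|^2$.

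The map $f_d\mapsto b_d$ is normal and preserves this decomposition. On the part belonging to $e$, its eigenvalues are Gauss sums modulo $d$ of characters whose conductor divides $e$. Since $(h,d)=1$, these have modulus at most $\sqrt e$. Using the large sieve once more,

$$\sum_{D_0<d\leqslant D}\|b_d\|^2\leqslant\sum_{D_0<d\leqslant D}d^{-2}\sum_{e\mid d}eS_e\ll D_0^{-1}\sum_{e\leqslant D}S_e\ll D_0^{-1}|\square|^2.$$

Thus $\sum_{z\in\square'}|\Theta(z)|\ll|\square||\square'|D_0^{-1/2}$. Whatever the value of $U$, we have $U^{-1}\phi_1(t/U)\ll(|t|+HD^{-2})^{-1}$. Summing with this weight over the squares, and then over $h$, we find that the moduli $d>D_0$ contribute $O(ED_0^{-1/2}\log X)$.

### Small moduli

We need two classical facts. The first is the prime number theorem for intervals $(x,x+y]$ with $x^{4/5}\leqslant y\leqslant x$, in reduced classes to moduli at most $(\log x)^A$, with error $O(y(\log x)^{-A})$; see [HI].

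Sum over one prime factor $b\in\mathcal P$ of $h_2$, keeping $h'=h/b^3$ fixed. Let $U_0=H(\log X)^{-C}$, with $C$ sufficiently large in terms of $A$ and the exponent in $D_0$. For $d\leqslant D_0$ the sum

$$\sum_{b\in\mathcal P}U^{-1}\phi_1\Big(\frac{t-h'b^3}U\Big)c_d(t-h'b^3)$$

changes by $O(|\mathcal P|H^{-1}(\log X)^{-A})$ when $U$ is replaced by $U_0$, unless $t$ is within $U_0$ of an end of the range of $h'b^3$. Only $O(U_0H)$ pairs $w,z$ give such an exceptional $t=\det(w,z)$, and these may be estimated trivially. So we may take $U=U_0$.

The second fact is Mitsui's Siegel–Walfisz theorem for Hecke characters [Mi]. Applied to one prime factor at a time, and combined with the class number formula, it gives the following. Suppose $F$ has no fixed prime divisor. Let $\mathbb P$ denote probability for a uniformly distributed residue class $w$, and put

$$\mathfrak c_F=\prod_p\mathbb P(p\nmid F(w))\Big(1-\frac1p\Big)^{-1}.$$

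Let $\mathbb P_d$ be the uniform distribution on the classes modulo $d$ with $(F(w),d)=1$. For every rectangle $\mathcal R$ and every $d\leqslant D_0$,

$$\sum_{\substack{w\in\mathcal R\\w\equiv x\ (d)}}\alpha_F(w)=\mathfrak c_F\,\mathbb P_d(x)\int_{\mathcal R}\tilde\alpha(F(w))\,dw+O\big(M(\log X)^{-A}\big).\tag{7.2}$$

Fix $h$ and $z$, with $F(z)=rn$. The solutions of $\det(w,z)=h$ are $w_0+jz$, and by the correspondence behind (3.1),

$$nF(w_0+jz)=Q(a_0+nj,h)\tag{7.3}$$

for some integer $a_0$. Hence, for $p\nmid nh$,

$$\mathbb P\big(p\nmid F(w)\ \big|\ \det(w,z)\equiv h\ (p)\big)=1-g(p).$$

In particular $F$ has no fixed prime divisor.

The mean of $c_d(\det(w,z)-h)$ under $\mathbb P_d$ is multiplicative in $d$. It vanishes unless $d$ is squarefree, because $z$ is primitive. At a prime it equals

$$\frac{1-g(p)}{\mathbb P(p\nmid F(w))}-1\ll p^{-2}.$$

So $\mathfrak c_F$ times the sum of these means over $d\leqslant D_0$ is $\mathfrak S+O(D_0^{-1/2})$.

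We also have $\tilde\alpha'\ll1/M$, since $\tilde\alpha$ is a convolution of at least two factors. By (7.2) and (7.3), the sum over $w$ equals

$$\frac{\mathfrak S}n\int\tilde\alpha\Big(\frac{Q(a,h)}n\Big)da+O\big(X^\theta(\log X)^{-A}\big).$$

By Lemma 2 we may now drop the dash in (7.1). Finally, by Lemma 1 and (7.3), the pairs $(F,z)$ with given $n$, weighted by $1/|\operatorname{Aut}F|$, correspond to the $\rho(n)$ classes $a_0\pmod n$. This gives the main term of Proposition 2. With (3.5) and (6.1), the proof of that proposition is complete.

## 8. Congruence sums to larger moduli

We prove Proposition 3. Young's large sieve [Y, Theorem 1.3] states that

$$\sum_{q\leqslant P}\ \sum_{\substack{\chi\bmod q\\\text{primitive}}}\Big|\sum_{\substack{x_1x_2\leqslant U\\(x_1,x_2)=1}}v(x)\chi(x_1)\bar\chi(x_2)\Big|^2\ll(P^2+U)^{1+\varepsilon}\|v\|^2,$$

where $x_1,x_2$ are positive integers.

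Let $v$ be as in (4.1). For a lattice $\ell$ of prime index $p\in(P,2P]$, put

$$r_v(\ell)=\sum_{x\in\ell}v(x)-\frac1{p+1}\sum_xv(x).$$

We claim that, for every fixed $\eta>0$,

$$\sum_p\sum_\ell|r_v(\ell)|^2\ll X^\eta(P+V^2/P).\tag{8.1}$$

For each $p$ the subtracted term is the mean over $\ell$. We can therefore only increase the sum by subtracting $(p-1)^{-1}\sum_{p\nmid x_1x_2}v(x)$ instead. The lattices $x_1\equiv tx_2$ with $p\nmid t$ are then covered by orthogonality of characters and Young's inequality, in each quadrant separately. The two remaining lattices are covered by Cauchy's inequality, since a nonzero coordinate has $O(1)$ prime factors in $(P,2P]$. This proves (8.1).

Now consider

$$\sum_{m,n}\beta(n)a_{mn}\Big(\sum_{d\mid m}\lambda_d\Big)\sum_pc(p)\Big(1_{p\mid m}-\frac{\rho(p)}{p+1}\Big).\tag{8.2}$$

The first term in the last bracket gives the sum of the $A_{npd}$ in Proposition 3. If $\eta$ is small, Proposition 1 shows that the second gives the required main term. It remains to bound (8.2) by $O(EY^{-1/2})$.

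Separate $m$ from $n$ in $\Psi(mn/X)$ by a Mellin transform. We are left with forms $\mathcal B$ in which

$$\alpha(m)=\psi(m/M)\,m^{it}\Big(\sum_{d\mid m}\lambda_d\Big)\sum_pc(p)\Big(1_{p\mid m}-\frac{\rho(p)}{p+1}\Big).$$

Here $\psi$ is a fixed smooth cutoff and $|t|\leqslant X^\eta$.

Put $m=G_L(x)$, and expand the factors in front of the sum over $p$ into characters $e(\omega\cdot x)$. The divisor sum uses points of order at most $X^\eta$. The smooth factor has Fourier transform $O\big(Y^4V^2(1+V|\omega|X^{-2\eta})^{-3}\big)$. So the expansion has a majorant of mass $O(X^{8\eta})$ which does not depend on $L$. We absorb $e(\omega\cdot x)$ into $v$.

The form $G_L$ vanishes modulo $p$ on exactly $\rho(p)$ lattices of index $p$. Let $n(\ell)$ be the number of $L$ for which $\ell$ is one of these. By (3.6), $\sum_{p,\ell}n(\ell)^2\ll RP+R^2$. Hence, by (8.1),

$$\sup_v\sum_L|\langle\alpha_L,v\rangle|\ll X^{8\eta}\sup_v\sum_{p,\ell}n(\ell)|r_v(\ell)|\ll X^{9\eta}RV\Big(\frac{P^2}{RV^2}+\frac P{V^2}+\frac1R+\frac1P\Big)^{1/2}.$$

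By (2.4) and (3.3), each of the four terms is at most $X^{-\varepsilon}$. Take $\eta\leqslant\varepsilon/20$, and apply (4.1) and (3.5). This proves Proposition 3.

## 9. Combinatorial identities

By Proposition 1 and the upper bound sieve, the sum of $a_n$ over rough $n$ is $O(E/\log X)$. Passing to a subsequence, we may therefore assume that the limits

$$\int\varphi\,d\mu_k=\lim\frac{\log X}{\mathfrak SE}\sum_{p_1,\dots,p_k}a_{p_1\cdots p_k}\,\varphi\Big(\frac{\log p_1}{\log X},\dots,\frac{\log p_k}{\log X}\Big)$$

exist for all $k$ and all continuous $\varphi$ of compact support in $(0,\infty)^k$. Each $\mu_k$ is a nonnegative symmetric measure on the simplex $x_1+\dots+x_k=1$. Put

$$d\mu_k^0=\frac{dx_1\cdots dx_{k-1}}{x_1\cdots x_k},\qquad\sigma_k=\mu_k-\mu_k^0.$$

For $k=1$ these measures are numbers, and $\mu_1^0=1$. Our assumption that (2.2) fails says that

$$\sigma_1\leqslant-\tfrac12.\tag{9.1}$$

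The upper bound sieve also applies to the multiples of $p_1\cdots p_j$, on average, when this product is less than $X^{2/3-\varepsilon}$. Thus, on compact sets, the projection of $\mu_k$ to any group of coordinates with sum less than $\frac23$ is absolutely continuous. We may ignore a hyperplane which involves only such coordinates. In particular, we may assume that no set of coordinates has sum $\frac13$.

Call a point *good* if it has a coordinate $\varpi$ such that the other coordinates split into two groups, each with sum greater than $\frac13+\frac\varpi4$.

**LEMMA 7.** *The measure $\sigma_k$ vanishes on the good points.*

*Proof.* Let the smaller group have sum $\frac12-\theta$. Then $\varpi\leqslant2\theta$ and $\varpi<\frac23-4\theta$. The hyperplanes $4\theta=2^i\varpi$ involve only $\varpi$ and the smaller group, whose total is less than $\frac23$. We may therefore assume that (2.3) holds near our point.

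Cut the ranges of the primes into intervals of relative length $1/\log X$. Apply Proposition 2, with $\beta$ formed from the smaller group. Since $\rho(p)$ has mean one, the main terms add up to $\mu_k^0$. □

Write $|\mathbf x|=x_1+\dots+x_j$ and $x_0=1-|\mathbf x|$. Call $\mathbf x=(x_1,\dots,x_j)$ *admissible* if one of the following holds:

- (a) $x_0>\frac13$;
- (b) $x_0>\frac16$, $\ x_0+x_j>\frac13$, $\ 2x_0+3x_j<1$;
- (c) $x_j<\frac13$, $\ x_0+x_j<\frac23$, $\ 4x_0+3x_j>2$.

With $\varpi=x_j$ and $\frac12+\theta=x_0+x_j$, conditions (b) and (c) are the cases $\theta<0$ and $\theta>0$ of (2.4). We allow $j=0$ in (a).

**LEMMA 8.** *Let $\varphi$ be a bounded Borel function supported in a compact set of admissible points, all with coordinates greater than $\nu$. For small $\nu$,*

$$\Sigma_\nu(\varphi):=\sum_{i\geqslant1}\frac1{i!}\int_{y_1,\dots,y_i>\nu}\varphi(\mathbf x)\,d\sigma_{j+i}(\mathbf x,\mathbf y)\ll\frac{e^{-c/\nu}}\nu\int|\varphi|\frac{d\mathbf x}{x_1\cdots x_j}.\tag{9.2}$$

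*The constant $c>0$ and the implied constant depend only on the compact set. They can be chosen uniformly, also in $j$, for supports in $|\mathbf x|\leqslant\frac12$.*

*Proof.* This is an inequality between measures. It suffices to prove it when $\varphi$ is a product of continuous nonnegative functions of single coordinates.

The terms with $p^2\mid Q(a,h)$ for some $p>X^\nu$ are negligible. For $p\leqslant X^{1/3}$ this follows by counting $a$ in progressions. For larger $p$, the equation $kp^2-ra^2=sh^2$ has $O(X^\varepsilon)$ solutions in our range for each $h$ and each $k\ll X^{1/3}$.

The contribution of the measures $\mu_{j+i}$ is thus the limit of the normalized sum of $\varphi\,a_{p_1\cdots p_jm}$ over rough $m$. Bound the condition on $m$ above and below by sieve weights of level $X^\eta$. The fundamental lemma [FI4, Chapter 6] gives the main term with relative error $O(e^{-\eta/\nu})$. The remainders are covered by Proposition 1 in case (a), and by Proposition 3 in cases (b) and (c). If $|\mathbf x|\leqslant\frac12$ we can take $\eta=\frac17$.

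Since $\prod_{p<X^\nu}(1-g(p))\sim\mathfrak Se^{-\gamma}/(\nu\log X)$, where $\gamma$ is Euler's constant, this contribution equals

$$\frac{e^{-\gamma}}\nu\big(1+O(e^{-\eta/\nu})\big)\int\varphi\,\frac{d\mathbf x}{x_1\cdots x_j}.$$

The measures $\mu^0_{j+i}$ give the same integral, with $e^{-\gamma}$ replaced by Buchstab's function at $x_0/\nu$. That value is $e^{-\gamma}+O(e^{-x_0/\nu})$. □

**LEMMA 9.** *Let $k\geqslant5$, and let $x_1\geqslant\dots\geqslant x_k=\varpi>0$ have sum one. Suppose that the point is not good and that no set of coordinates has sum $\frac13$.*

*(i) If $x_1\leqslant\frac12$, then $\varpi\geqslant\frac1{15}$.*

*(ii) If $x_1<\frac13$, then some two coordinates have sum in $(\frac13,\frac25)$.*

*Proof.* Every subset of the first $k-1$ coordinates is either *light*, with sum at most $\frac13+\frac\varpi4$, or *heavy*, with sum at least $\frac23-\frac{5\varpi}4$. Since $\varpi\leqslant\frac15$, a light sum is less than $\frac25$, and two disjoint sets cannot both be heavy.

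We claim that if $\{x_1\}$ is light, then

$$x_4\geqslant\tfrac13-\tfrac32\varpi.\tag{9.3}$$

Otherwise we can add $x_4,\dots,x_{k-1}$ to $\{x_1\}$ one at a time without crossing from light to heavy. So $x_1+x_4+\dots+x_{k-1}\leqslant\frac13+\frac\varpi4$, and $x_3\leqslant x_2\leqslant x_1\leqslant\frac13-\frac{3\varpi}4$. The total is then at most $1-\frac\varpi4$, which is absurd.

For (i), suppose $\varpi<\frac1{15}$. A heavy sum then exceeds $\frac12$, so (9.3) holds. This contradicts $4x_4\leqslant1-\varpi$.

For (ii), (9.3) again holds. Suppose that no pair has sum in $(\frac13,\frac25)$. Then every light pair has sum less than $\frac13$. The pair $\{x_2,x_4\}$ is light, since otherwise $\{x_1,x_3\}$ would be heavy as well. Hence $x_1+(x_2+x_4)+(x_3+x_5)<1$, and $k\geqslant6$.

A triple which contains two of $x_1,\dots,x_4$ has sum at least $\max(3\varpi,\frac23-2\varpi)\geqslant\frac25$. So $\{x_3,x_4,x_5\}$ is heavy. If $k\geqslant7$ then $\{x_1,x_2,x_6\}$ is heavy too, which is impossible. If $k=6$ then $\{x_1,x_2\}$ is light, and the total is at most $3(x_1+x_2)<1$. □

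## 10. Completion of the proof

**Five or more prime factors.** We show that $\sigma_k=0$ for all $k\geqslant5$.

First consider points with a coordinate less than $\frac1{15}$. If all coordinates are at most $\frac12$, Lemmas 7 and 9(i) apply.

For the other points let $\varphi(\mathbf x)$ be a continuous function of $k-1$ variables, with compact support in the region $|\mathbf x|<\frac12$, $\min x_i<\frac1{15}$. For $l\geqslant0$ let $\varphi_l(\mathbf x,t_1,\dots,t_l)$ equal $\varphi(\mathbf x)$ if all $t_i>\nu$ and $|\mathbf x|+|\mathbf t|<\frac12$, and zero otherwise. By Lemma 8,

$$\sum_{l\geqslant0}\frac{(-1)^l}{l!}\Sigma_\nu(\varphi_l)\ll_\varphi\nu^{-2}e^{-c/\nu}.$$

The left side equals

$$\sum_{i\geqslant1}\frac1{i!}\int_{y_1,\dots,y_i>\nu}\varphi(\mathbf x)\Big(\sum_I(-1)^{|I|}\Big)d\sigma_{k-1+i}(\mathbf x,\mathbf y),$$

where $I$ runs over the subsets of $\{1,\dots,i\}$ with $|\mathbf x|+\sum_{t\in I}y_t<\frac12$.

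For $i=1$ the inner sum is one. For $i\geqslant2$ it vanishes if some $y_t>\frac12$, since $I$ is then an arbitrary set of the other indices. Where no $y_t$ exceeds $\frac12$, we already know that the measure vanishes. Letting $\nu\to0$, we get $\int\varphi\,d\sigma_k=0$.

In particular $\sigma_k=0$ for $k>15$. We continue by downward induction. If $\sigma_{k'}=0$ for all $k'>k$, then (9.2) with $j=k-1$ and $\nu\to0$ shows that $\sigma_k$ vanishes wherever the omission of one coordinate leaves an admissible point, in some order.

For $k\geqslant5$ this covers almost every point which is not good. If $x_1>\frac13$ we use (a). Otherwise Lemma 9(ii) provides a pair with sum in $(\frac13,\frac25)$. Taking its larger member as $x_0$ and its smaller as $x_j$, we have (b). Hence $\sigma_k=0$ for $k\geqslant5$.

**At most four prime factors.** The same argument applies for $k=4$, with (a) and (c). In decreasing order of the coordinates, $\sigma_4$ is supported on

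$$x_1\leqslant\tfrac13,\qquad4x_1+3x_2\leqslant2.$$

There $x_1+x_2\leqslant\frac47$ and $x_2\leqslant\frac27$, so $x_4\geqslant\frac17$. Every pair of coordinates therefore lies in

$$\Omega=\big\{(x,y):\ \tfrac17\leqslant x,y\leqslant\tfrac13,\ \ \tfrac37\leqslant x+y\leqslant\tfrac47\big\}.$$

By (9.2) with $j=2$, the measure $\sigma_3$ is supported on the permutations of $(x,y,1-x-y)$ with $(x,y)\in\Omega$. By (9.2) with $j=1$, the smaller coordinate on the support of $\sigma_2$ lies in $[\frac17,\frac13]\cup[\frac37,\frac12]$.

For a point of a simplex, let $N_1$ and $N_2$ count its coordinates in $[\frac17,\frac13]$ and in $[\frac37,\frac47]$. Let $N_3$ count its unordered pairs of coordinates in $\Omega$. Case (a) of Lemma 8, with $j=0,1,2$ and $\nu\to0$, gives

$$\sum_{k\leqslant4}\frac1{k!}\int\big(1-N_1-\tfrac12N_2+\tfrac12N_3\big)\,d\sigma_k=0.$$

On the supports of $\sigma_1,\sigma_2,\sigma_3,\sigma_4$ the integrand takes the values $1,0,-1,0$ respectively. Since $\mu_3\geqslant0$, it follows that

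$$\sigma_1=\frac16\int d\sigma_3\geqslant-\frac12\iint_\Omega\frac{dx\,dy}{xy(1-x-y)}.$$

The region $\Omega$ is the hexagon with vertices $\frac1{21}(3,6)$, $\frac1{21}(3,7)$, $\frac1{21}(5,7)$ and their mirror images. Its area is $\frac{19}{882}$. The function $xy(1-x-y)$ is log-concave, so its minimum on $\Omega$ is attained at a vertex, and this minimum is $\frac8{343}$. Therefore

$$\sigma_1\geqslant-\frac12\cdot\frac{19}{882}\cdot\frac{343}8=-\frac{133}{288}>-\frac12.$$

This contradicts (9.1). Theorem 2 follows, and with it Theorem 1. □
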